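\documentclass[12pt]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\eref}[1]{(\ref{e.#1})}
\newcommand{\tref}[1]{Theorem \ref{t.#1}}
\newcommand{\lref}[1]{Lemma \ref{l.#1}}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ep}{\varepsilon}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\jb}[1]{\langle #1 \rangle}

\begin{document}

\title{The mobility edge of the regular tree Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

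\begin{abstract}
We prove that the Anderson model on a regular tree of any degree at least three has a sharp mobility edge at low disorder. The spectrum is purely absolutely continuous between two energies and pure point outside them. This closes the two energy windows left open by Drogin--Smart, under the same hypotheses, and we obtain an expansion of the edges. We also prove, at every disorder and for every single-site law with a density, that there is no singular continuous spectrum and that the spectral radius of a transfer operator decides the spectral type.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Mobility edge results}

A weak random potential on a regular tree is known to produce both extended and localized states. The available theorems stop short of the energies where one phase turns into the other. This paper determines the spectral type at all energies.

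Fix $K \geq 2$ and write $\T$ for the tree in which every vertex has $K+1$ neighbors. Consider the operator
\begin{equation*}
(H f)(p) = \sum_{q \sim p} f(q) - V(p) f(p)
\end{equation*}
on $\ell^2(\T)$, where the $V(p)$ are independent with a common density $\nu$. Say that $H$ is absolutely continuous, or pure point, in a Borel set when the restriction of every spectral measure of $H$ to the set is purely of that type. Low disorder is understood as in Drogin--Smart \cite{DS}: for a small $\beta > 0$ and some $L \geq 1$,
\begin{equation}
\label{e.moment}
\E V(p)^4 \leq \beta^4
\end{equation}
and
\begin{equation}
\label{e.regularity}
\P(|V(p) - x| < t) \leq \frac{L t}{s} \, \P(|V(p) - x| < s) \quad \mbox{for } x \in \R \mbox{ and } 0 < t < s < \beta.
\end{equation}
Let $\tau$ be the essential supremum of $\nu(x)$ over $|x - \E V(p)| \geq 1/100$. For small $\beta$, the two hypotheses give $\nu \leq C \beta^{-1}$ and $\tau \leq C \beta^3$.

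\begin{theorem}
\label{t.edge}
There are $C > 1 > \delta > 0$, determined by $(K,L)$, with the following property. If \eref{moment} and \eref{regularity} hold with $\beta < \delta$, then there are deterministic energies $E_- < E_+$ such that $H$ is almost surely absolutely continuous in $(E_-,E_+)$ and pure point in $\R \setminus (E_-,E_+)$. Writing $\V$ for variance,
\begin{equation}
\label{e.edge}
\left| E_\pm + \E V(p) \mp \left( K + 1 + \frac{K}{K^2-1} \V V(p) \right) \right| \leq C (\beta^3 + \sqrt \tau).
\end{equation}
\end{theorem}

The error in \eref{edge} is always $O(\beta^{3/2})$, and it is $O(\beta^3)$ for a Gaussian potential. When $\nu$ has full support, the spectrum of $H$ is $\R$, so both phases are present and they meet exactly at $E_\pm$.

The absence of a third spectral type has nothing to do with low disorder.

\begin{theorem}
\label{t.nosc}
For every $K \geq 2$ and every density $\nu$, the operator $H$ almost surely has no singular continuous spectrum.
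\end{theorem}

\tref{edge} sharpens the following result, which is used here for the energies away from $\pm(K+1)$ and for nothing else.

\begin{theorem}[Drogin--Smart {\cite[Theorem 1.3]{DS}}]
\label{t.ds}
Let $\ep > 0$. If \eref{moment} and \eref{regularity} hold and $\beta$ is small in terms of $(K,L,\ep)$, then $H$ is almost surely absolutely continuous in $\{|E| < K+1-\ep\}$ and pure point in $\{|E| > K+1+\ep\}$.
\end{theorem}

The localization half of \tref{ds} is due to Aizenman \cite{A}. The delocalization half extends work of Klein \cite{K} and Aizenman--Warzel \cite{AW}. Short proofs of delocalization inside the free spectrum were found recently by Jak\v{s}i\'c--Last--Warzel \cite{JLW} and Jak\v{s}i\'c--Last \cite{JL26}. A mobility edge near $K+1$ was predicted by Abou-Chacra--Thouless \cite{AT}. Formal low disorder expansions of the edge go back to that paper and to Miller--Derrida \cite{MD}, and no priority is claimed for the coefficient in \eref{edge}. Results on the transition were announced by Kunz--Souillard \cite{KS83}.

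The closest rigorous result is that of Aggarwal--Lopatto \cite{AL}, who built on Bapst \cite{B} to obtain sharp mobility edges when $K$ is large, the disorder is of order $K \log K$, and the density is positive and suitably regular. Liu--Lopatto \cite{LL} studied the corresponding problem on random regular graphs. \tref{edge} treats low disorder and every $K$, and its density need not be continuous or positive. As far as we know, singular continuous spectrum had been excluded only in particular regimes such as the ones above. The general question is raised in \cite[Section 2.5]{AW}.

\subsection{The Abou-Chacra--Anderson--Thouless criterion}

For $z$ in the upper half-plane $\H$, let $G_z = (H-z)^{-1}$. For $p \sim q$, let $g^p_q = g^p_q(z) \in \H$ be the diagonal entry at $q$ of the resolvent of $H$ restricted to $\T \setminus \{p\}$. The Schur complement formula gives
\begin{equation}
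\label{e.recursion}
\frac{-1}{G_z(p,p)} = z + V(p) + \sum_{q \sim p} g^p_q
\quad \mbox{and} \quad
\frac{-1}{g^p_q} = z + V(q) + \sum_{r \sim q,\, r \neq p} g^q_r.
\end{equation}
In the second identity, the $K$ variables $g^q_r$ are copies of $g = g^p_q$ that are independent of each other and of $V(q)$. For almost every $E$, the limit $g(E+i0)$ almost surely exists and is finite and nonzero.

Following \cite{DS}, project the law of this limit onto the real line. Let $\sigma_z(x) = \pi^{-1} |x-z|^{-2} \Im z$ be the Cauchy density, interpreted as a point mass for real $z$, and set
\begin{equation*}
\mu_E = \E \sigma_{g(E+i0)}, \qquad \nu_E = \nu(\cdot - E), \qquad \rho_E = \nu_E * \mu_E^{*(K-1)}.
\end{equation*}
For $k = 1,2$, define the involution
\begin{equation*}
(U_k f)(x) = |x|^{-k} f(-1/x).
\end{equation*}
Then $U_2$ is the pushforward of densities by $x \mapsto -1/x$, and $U_1$ is unitary on $L^2(\R)$. Since $\sigma_z * \sigma_{z'} = \sigma_{z+z'}$ and $U_2 \sigma_z = \sigma_{-1/z}$, the recursion \eref{recursion} shows $\mu_E$ is a density satisfying
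\begin{equation}
\label{e.fixed}
\mu_E = U_2(\nu_E * \mu_E^{*K}) = U_2(\rho_E * \mu_E).
\end{equation}

For $\rho \in L^1(\R)$, define the transfer operator
\begin{equation*}
T_\rho f = K U_1(\rho * f) \quad \mbox{on } L^2(\R).
\end{equation*}
Write $T_E = T_{\rho_E}$ and let $\Lambda(E)$ be its spectral radius. Set $\Lambda = 0$ on the null set where $\mu_E$ is undefined.

\begin{theorem}
\label{t.criterion}
For every $K \geq 2$ and every density $\nu$, the operator $H$ is almost surely absolutely continuous in $\{\Lambda > 1\}$ and pure point in $\{\Lambda \leq 1\}$.
\end{theorem}

This is a rigorous form of the stability criterion of Abou-Chacra--Anderson--Thouless \cite{AAT}. Aizenman--Warzel \cite{AW} proved a criterion in terms of fractional moments, which was related to transfer operators in \cite{B,AL}. Their criterion assumes a bounded and regular density that is locally bounded below, and it says nothing about the set where equality holds. \tref{criterion} includes that set, and its proof does not use the earlier criterion.

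\subsection{Spectral radius estimates}

For $E > 2\sqrt K$, let $w_E = (-E + \sqrt{E^2-4K})/(2K)$ be the value of $g$ at zero disorder. It solves $Kw^2 + Ew + 1 = 0$, and $w_{K+1} = -1/K$. \tref{edge} follows from the criterion and the next estimate.

\begin{theorem}
\label{t.radius}
There are $C > 1 > \ep > 0$, determined by $(K,L)$, with the following property. Suppose \eref{moment} and \eref{regularity} hold, $\beta \leq \ep^2$, and $\E V(p) = 0$. On $I = [K+1-\ep,K+1+\ep]$, the function $\Lambda$ agrees almost everywhere with a continuous function. This function takes the value $1$ at most twice and satisfies
\begin{equation}
\label{e.expansion}
\left| \Lambda(E) - K |w_E| \left( 1 + \frac{w_E^2 \, \V V(p)}{(1-w_E^2)(1-Kw_E^2)} \right) \right| \leq C(\beta^3 + \sqrt\tau).
\end{equation}
\end{theorem}

\subsection{The method}

Section 2 shows that the generalized eigenfunctions of the singular spectrum are square summable. At a singular energy, only boundedly many vertices send a definite fraction of their current into every branch, while any given vertex is likely to do so. The mass transport principle makes these facts incompatible with an infinite $\ell^2$ norm. The principle is borrowed from percolation theory \cite{BLPS}, and the count of vertices resembles the trifurcation count of Burton--Keane \cite{BK}. Section 3 compares each phase with $\Lambda$.

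Sections 4 and 5 concern low disorder. The difficulty is that $T_E$ has no spectral gap in the limit $\beta \to 0$. The limiting M\"obius map has an attracting and a repelling fixed point, and both contribute the same leading eigenvalue. Instead of proving monotonicity of $\Lambda$, as is done for large $K$ in \cite{AL}, we bound two derivatives of $\mu_E$ in the energy and show that $\Lambda = 1$ cannot have three solutions. The bounds are propagated along the iteration of \eref{fixed}, a strategy that \cite{DS} used for tail bounds.

\subsection{Standard tools}

Three classical facts are used throughout.

The first concerns Poisson integrals of finite positive measures $m$ and $m'$ on $\R$, evaluated at $E + i\eta$ as $\eta \to 0$; see \cite{J}. The Poisson integral of $m$ converges Lebesgue almost everywhere to the density of the absolutely continuous part. The singular part is the restriction of $m$ to the set where the Poisson integral tends to infinity. The ratio of the Poisson integrals of $m'$ and $m$ converges $m$-almost everywhere to the density, with respect to $m$, of the part of $m'$ that is absolutely continuous with respect to $m$.

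The second is spectral averaging \cite{SW}. If $m_p$ is the spectral measure of $H$ at the vertex $p$, then the integral of $m_p$ over $V(p) \in \R$, with the other values of $V$ fixed, is Lebesgue measure.

The third is the Krein--Rutman theorem \cite{KR}. If an operator $T$ on $L^2$ preserves positivity, has compact square, and has spectral radius $r > 0$, then $T$ and $T^*$ have nonnegative eigenfunctions with eigenvalue $r$. (The usual statement gives such an eigenfunction $u$ of $T^2$, and $ru + Tu$ is one for $T$.)

\section{Mass transport}

In this section and the next, $\nu$ is an arbitrary density. Define a measure of mass at most one on pairs $(V,E)$ by
\begin{equation*}
Q_p(dV,dE) = \P(dV) \, m_p^{\mathrm{sing}}(dE).
\end{equation*}
Spectral averaging has the following consequence:
\begin{equation}
\label{e.averaging}
\mbox{a $(\P \otimes dE)$-null set that does not depend on $V(p)$ is $Q_p$-null.}
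\end{equation}
Fix a vertex $o \in \T$.

The first lemma expresses the dependence of $Q_p$ on $p$ through a generalized eigenfunction. The equivalence of the measures is known in much greater generality \cite{JL00}.

\begin{lemma}
\label{l.cocycle}
The measures $Q_p$ have the same null sets. For $Q_o$-almost every $(V,E)$, all the limits $g^p_q = g^p_q(E+i0)$ are real and satisfy $g^p_q g^q_p = 1$. The function defined by $\psi(o) = 1$ and $\psi(q) = -g^p_q \psi(p)$ for $p \sim q$ solves $H\psi = E\psi$ pointwise, and
\begin{equation}
\label{e.cocycle}
dQ_p = \psi(p)^2 \, dQ_o.
\end{equation}
\end{lemma}

\begin{proof}
Fix $p \sim q$ and write $a = g^q_p(z)$ and $b = g^p_q(z)$ with $z = E+i\eta$. By \eref{recursion}, $G_z(p,p) = a/(1-ab)$ and $G_z(q,q) = b/(1-ab)$. Since $b$ does not depend on $V(p)$, it has a finite nonzero limit $Q_p$-almost everywhere by \eref{averaging}. Also $1/a - b = 1/G_z(p,p) \to 0$ holds $Q_p$-almost everywhere. Thus $ab \to 1$, and the limits are real because $a,b \in \H$. The ratio
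\begin{equation*}
\frac{\Im G_z(q,q)}{\Im G_z(p,p)} = \frac{|b|^2 \Im a + \Im b}{\Im a + |a|^2 \Im b}
\end{equation*}
lies between $|b|^2$ and $|a|^{-2}$, so it converges to $b(E+i0)^2$. Hence $dQ_q \geq b^2 dQ_p$. By symmetry $dQ_p \geq a^2 dQ_q$, so the measures are equivalent and equality holds. Finally, the first identity in \eref{recursion} becomes $E + V(p) + \sum_{q \sim p} g^p_q = 0$, which is the eigenvalue equation at $p$.
\end{proof}

For $z = E + i\eta$ with $\eta \in \{1, 1/2, 1/3, \dots\}$ and $p \sim q$, define
\begin{equation*}
\theta_\eta(p,q) = \frac{\Im g^p_q}{\eta + \sum_{r \sim p} \Im g^p_r}.
\end{equation*}
Call $p$ \emph{$(\gamma,\eta)$-balanced} if $\theta_\eta(p,q) \geq \gamma$ for all $q \sim p$. Branching makes a given vertex likely to be balanced.

\begin{lemma}
\label{l.tight}
As $\gamma \to 0$, $\sup_\eta Q_o(o \mbox{ is not $(\gamma,\eta)$-balanced}) \to 0$.
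\end{lemma}

\begin{proof}
Fix an $E$ such that $\inf_\eta |g(E+i\eta)| > 0$ almost surely. Almost every $E$ qualifies. The imaginary part of \eref{recursion} is
\begin{equation}
\label{e.imaginary}
\Im g^p_q = |g^p_q|^2 \Big( \eta + \sum_{r \sim q,\, r \neq p} \Im g^q_r \Big).
\end{equation}
Iterate $n$ times to obtain $\Im g \geq Z_n \max_i \Im g_i$, where the $g_i$ are $K^n$ independent copies of $g$ and the random variable $Z_n > 0$ does not depend on $\eta$. A further independent copy $g'$ satisfies $\Im g' > \max_i \Im g_i$ with probability at most $K^{-n}$. Therefore
\begin{equation*}
\P(\Im g < t \Im g') \leq \P(Z_n < t) + K^{-n},
\end{equation*}
and the ratios $\Im g' / \Im g$ are tight as $\eta$ varies. So are the ratios $\eta / \Im g \leq |g|^{-2}$. This proves the lemma with $\P$ in place of $Q_o$ for almost every $E$. By dominated convergence, it holds for the product of $\P$ and a Gaussian measure in $E$. The events do not depend on $V(o)$, and on such events the finite measure $Q_o$ is absolutely continuous with respect to that product by \eref{averaging}.
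\end{proof}

At a singular energy, however, few vertices can be balanced at once.

\begin{lemma}
\label{l.count}
For $Q_o$-almost every $(V,E)$, every finite $B \subseteq \T$, and every $\gamma > 0$,
\begin{equation*}
\limsup_{\eta \to 0} \# \{ p \in B : p \mbox{ is $(\gamma,\eta)$-balanced} \} \leq 2/\gamma.
\end{equation*}
\end{lemma}

\begin{proof}
With $a$ and $b$ as in the proof of \lref{cocycle}, use $|ab| \to 1$ to obtain
\begin{equation*}
\theta_\eta(p,q) + \theta_\eta(q,p) = \frac{|a|^2 \Im b}{\Im a + |a|^2 \Im b} + \frac{\Im a}{\Im a + |b|^{-2} \Im b} \to 1.
\end{equation*}
Suppose all vertices of a nonempty $B' \subseteq B$ are balanced along a sequence $\eta \to 0$. Let $S$ be the smallest subtree containing $B'$. Since $\sum_{q \sim p} \theta_\eta(p,q) \leq 1$ and $S$ has $|S|-1$ edges,
\begin{equation*}
\limsup_{\eta \to 0} \sum_{p \in S} \ \sum_{q \sim p,\, q \notin S} \theta_\eta(p,q) \leq |S| - (|S|-1) = 1.
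\end{equation*}
A vertex of $B'$ with at most two neighbors in $S$ contributes at least $\gamma$ to the sum, because $K + 1 \geq 3$. So there are at most $1/\gamma$ such vertices. They include all the leaves of $S$, and a finite tree has no more vertices of degree at least three than it has leaves.
\end{proof}

The symmetry of the tree plays the last two lemmas against each other.

\begin{lemma}
\label{l.summable}
For $Q_o$-almost every $(V,E)$, the function $\psi$ lies in $\ell^2(\T)$.
\end{lemma}

\begin{proof}
Some automorphism of $\T$ exchanges $o$ and $p$, and it preserves the law of $V$. Thus $Q_p(o \mbox{ is balanced}) = Q_o(p \mbox{ is balanced})$. Sum over a finite set $B$ and use \eref{cocycle} to obtain
\begin{equation*}
\int_{\{o \text{ is balanced}\}} \sum_{p \in B} \psi(p)^2 \, dQ_o = \int \# \{ p \in B : p \mbox{ is balanced} \} \, dQ_o.
\end{equation*}
By \lref{count} and Fatou's lemma, the upper limit of the right side as $\eta \to 0$ is at most $2/\gamma$. Markov's inequality gives
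\begin{equation*}
Q_o \Big( \sum_{p \in B} \psi(p)^2 > R \Big) \leq \frac{2}{\gamma R} + \sup_\eta Q_o(o \mbox{ is not $(\gamma,\eta)$-balanced}).
\end{equation*}
Send $B \uparrow \T$, then $R \to \infty$, and then $\gamma \to 0$, using \lref{tight}.
\end{proof}

\section{The transfer operator}

This section compares the two phases with $\Lambda$. All Green's functions are evaluated at $E + i0$. Write $M_y(x) = -1/(x+y)$, and let $1_R$ be the indicator of $\{R^{-1} \leq |x| \leq R\}$.

The operator $T_\rho$ and the compactness of its square are familiar from the Kunz--Souillard method in one dimension \cite{KS80}.

\begin{lemma}
\label{l.compact}
If $\rho \in L^1(\R)$, then $T_\rho^2$ is compact. If $\rho_R \to \rho$ in $L^1(\R)$ as $R \to \infty$, then the spectral radii of $T_{\rho_R}$ and $1_R T_{\rho_R} 1_R$ converge to that of $T_\rho$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be convolution with $\rho$ and let $P$ be the indicator of $[-1,1]$. The operators $\mathcal C P$ and $P \mathcal C$ are Hilbert--Schmidt if $\rho \in L^2$, and so compact in general. Since $U_1 = P U_1 + U_1 P$, the operator $\mathcal C U_1 \mathcal C$ is compact and
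\begin{equation*}
\mathcal C 1_R U_1 \mathcal C = (\mathcal C P) 1_R U_1 \mathcal C + \mathcal C U_1 1_R (P \mathcal C) \to \mathcal C U_1 \mathcal C
\end{equation*}
in norm. Together with $\|T_\rho - T_{\rho_R}\| \leq K \|\rho - \rho_R\|_{L^1}$, this shows $T_{\rho_R}^2$ and $(1_R T_{\rho_R})^2$ converge in norm to $T_\rho^2$. Conclude by continuity of the spectral radius at compact operators.
\end{proof}

By \eref{imaginary}, the probability that $g$ is real equals its own $K$th power, so it is zero or one. This zero-one law is \cite[Lemma 4.1]{AW}. When $g$ is not real, the square root of the Cauchy density is a strict subsolution. Square roots of spectral densities are used for a different purpose in \cite{JLW}.

\begin{lemma}
\label{l.subsolution}
If $\Im g(E+i0) > 0$ almost surely, then $\Lambda(E) > 1$.
\end{lemma}

\begin{proof}
Let $u = \E \sqrt{\sigma_g}$. Then $u > 0$ and $\|u\|_{L^2} \leq 1$. Write \eref{recursion} as $-1/g = X = E + h + g_1 + \cdots + g_K$, where $h$ has density $\nu$. The variable $\zeta_k = X - g_k \in \H$ is independent of $g_k$, and $\E \sigma_{\zeta_k} = \rho_E$. Compute
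\begin{equation*}
\sqrt{\sigma_X(x)} < \sum_{k=1}^K \frac{\sqrt{\Im g_k / \pi}}{|g_k + \zeta_k - x|} \leq \sum_{k=1}^K \int \frac{\sqrt{\Im g_k / \pi}}{|g_k + y - x|} \sigma_{\zeta_k}(y) \, dy = \sum_{k=1}^K (\sigma_{\zeta_k} * \sqrt{\sigma_{g_k}})(x),
\end{equation*}
using strict subadditivity of the square root and then the Poisson formula for the bounded holomorphic function $\zeta \mapsto (g_k + \zeta - x)^{-1}$. Since $\sqrt{\sigma_g} = U_1 \sqrt{\sigma_X}$, taking expectations gives $u < T_E u$ almost everywhere. In particular $\Lambda(E) \geq 1$. Integrate the strict inequality against a nonnegative eigenfunction of $T_E^*$ with eigenvalue $\Lambda(E)$ to conclude.
\end{proof}

For $p \sim q$, define the Simon--Wolff sum $S^p_q = \sum \prod_{k=1}^n |g^{p_{k-1}}_{p_k}|^2$, taken over all simple paths $p_0, \dots, p_n$ with $p_0 = p$ and $p_1 = q$. It satisfies
\begin{equation}
\label{e.sw}
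S^p_q = |g^p_q|^2 \Big( 1 + \sum_{r \sim q,\, r \neq p} S^q_r \Big).
\end{equation}
The next lemma shows the transfer operator is irreducible on the singular spectrum, whatever the support of $\nu$.

\begin{lemma}
\label{l.irreducible}
For $Q_o$-almost every $(V,E)$, the energy $E$ satisfies
\begin{equation}
\label{e.localized}
\P(g^p_q \in \R \mbox{ and } S^p_q < \infty) = 1 \quad \mbox{and} \quad \mu_E > 0 \mbox{ almost everywhere.}
\end{equation}
\end{lemma}

\begin{proof}
By \eref{imaginary} and \eref{sw}, the probability in \eref{localized} equals its own $K$th power. The event holds $Q_p$-almost everywhere by Lemmas \ref{l.cocycle} and \ref{l.summable}. By \eref{averaging}, the pairs $(V,E)$ for which the event holds although it has probability zero at $E$ form a $Q_p$-null set. This proves the first property, under which $\mu_E$ is the density of $g$.

Let $\Sigma = \{\mu_E > 0\}$, using a jointly measurable version of the density. Let $j(x) = 1/x$ and $\Sigma_0 = \Sigma \cap j\Sigma$. By \eref{averaging} and the equivalence of $Q_p$ and $Q_q$, both $g^p_q$ and $g^q_p = 1/g^p_q$ lie in $\Sigma$ almost everywhere for $Q_p$. So $g^p_q \in \Sigma_0$, and one more application of \eref{averaging} shows $\Sigma_0$ has positive Lebesgue measure for $Q_p$-almost every $(V,E)$.

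Fix such an $E$ and work modulo null sets. By \eref{fixed},
\begin{equation}
\label{e.stationary}
\mu_E(B) = \int \mu_E(M_y^{-1} B) \rho_E(y) \, dy
\end{equation}
for Borel sets $B$. Taking $B = \Sigma$ shows $M_y \Sigma \subseteq \Sigma$ for $\rho_E$-almost every $y$. Since $j M_y j = M_y^{-1}$, also $M_y^{-1} j\Sigma \subseteq j\Sigma$. Taking $B = j\Sigma$ in \eref{stationary} shows these last two sets have the same $\mu_E$-measure, so $\Sigma_0 \subseteq M_y^{-1} j\Sigma$. Thus $M_y \Sigma_0 \subseteq \Sigma_0$, and conjugating by $j$ gives equality. This means $\Sigma_0 + y = -1/\Sigma_0$ for a set of $y$ of positive measure. The translations preserving $\Sigma_0$ therefore form a subgroup of $\R$ of positive measure, which must be $\R$. Hence $\Sigma_0$ has full measure.
\end{proof}

The upper bound on $\Lambda$ is a first moment estimate under a change of measure along one path.

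\begin{lemma}
\label{l.upper}
If $E$ satisfies \eref{localized}, then $\Lambda(E) \leq 1$.
\end{lemma}

\begin{proof}
Step 1. Let $p_0, \dots, p_{n+1}$ be a simple path, $x_k = g^{p_{k+1}}_{p_k}$, and $S_k = S^{p_{k+1}}_{p_k}$. By \eref{recursion} and \eref{sw},
\begin{equation*}
x_k = M_{Y_k}(x_{k-1}) \quad \mbox{and} \quad S_k = x_k^2 (Z_k + S_{k-1}),
\end{equation*}
where the pairs $(Y_k,Z_k)$ are independent, identically distributed, and independent of $(x_0,S_0)$. Here $Y_k$ has density $\rho_E > 0$ and $1 \leq Z_k < \infty$. Let $\Pi_k = |x_1 \cdots x_k|$ and $\Pi_0 = 1$. With $p_n$ and $p_{n+1}$ fixed, the sum of $\Pi_n^2 S_0$ over the $K^n$ choices of $p_0$ is at most $S_n$. Therefore
\begin{equation}
\label{e.firstmoment}
1 \geq K^n \, \E \frac{\Pi_n^2 S_0}{S_n} = K^n \, \E \Big( 1 + S_0^{-1} \sum_{k=1}^n Z_k \Pi_{k-1}^{-2} \Big)^{-1}.
\end{equation}

Step 2. Fix $R > 1$ and let $\rho'$ be the density of the measure $\E[e^{-Z_1/R}; Y_1 \in dy]$. It is positive almost everywhere and tends to $\rho_E$ in $L^1$ as $R \to \infty$. By \lref{compact}, it suffices to show the spectral radius $r$ of $T = 1_R T_{\rho'} 1_R$ is at most one. Assume $r > 0$ and choose an eigenfunction $u \geq 0$ with $Tu = ru$. On the support of $1_R$,
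\begin{equation*}
(Tf)(x') = \int f(x) t(x,x') \, dx \quad \mbox{with} \quad t(x,x') = K |x'|^{-1} \rho'(-x - 1/x') > 0,
\end{equation*}
so $u$ is positive there. The substitution $x' \mapsto 1/x'$ shows $v(x) = |x|^{-1} u(1/x)$ solves $T^* v = r v$. Normalize $\int uv = 1$, and define a probability measure $\P'$ by
\begin{equation*}
\frac{d\P'}{d\P} = \frac{K^n}{r^n} \frac{u(x_0)}{\mu_E(x_0)} \, v(x_n) \, \Pi_n \prod_{k=1}^n 1_R(x_k) e^{-Z_k/R}.
\end{equation*}
Under $\P'$, the sequence $(x_0,\dots,x_n)$ has density $r^{-n} u(x_0) v(x_n) \prod_k t(x_{k-1},x_k)$. It is thus the initial segment of a stationary Markov chain, which is ergodic because its transition density is positive.

Step 3. The stationary law $u(x) u(1/x) |x|^{-1} dx$ is invariant under $x \mapsto 1/x$, so the bounded function $\log |x|$ has mean zero. The ergodic theorem gives $n^{-1} \max_{k \leq n} |\log \Pi_k| \to 0$ in $\P'$-probability. The $\P'$-laws of $(x_0,S_0)$ and of $x_n$ do not depend on $n$, and $\E' Z_k \leq R r^{-1} \int v \, T_E u < \infty$. Hence, for any $\gamma > 0$ and large $n$, with $\P'$-probability at least $1/2$, all of
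\begin{equation*}
u(x_0)/\mu_E(x_0), \quad v(x_n), \quad S_0^{-1}, \quad Z_k, \quad \Pi_k, \quad \Pi_k^{-1} \qquad (k \leq n)
\end{equation*}
are at most $e^{\gamma n}$. Restricting \eref{firstmoment} to this event gives $1 \geq \frac12 r^n e^{-3\gamma n} (1 + n e^{4\gamma n})^{-1}$. Send $n \to \infty$ and then $\gamma \to 0$.
\end{proof}

\section{Regularity in the energy}

This section and the next assume the hypotheses of \tref{radius}, with $\ep$ small in terms of $(K,L)$ and $\beta \leq \ep^2$. All energies lie in $I$. Constants $C > 1 > c > 0$, and those implied by $O(\cdot)$, are determined by $(K,L)$ and can change from line to line. The symbol $o(1)$ stands for a quantity that tends to zero with $\ep$, uniformly in $\beta$, $\nu$, and the energies. Write $\jb{x} = 1 + |x|$ and
\begin{equation*}
J = [-1.06,1.06], \qquad y_* = K + \frac1K, \qquad \varphi_*(x) = \frac{1}{x+K}.
\end{equation*}
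Fix an even smooth cutoff $0 \leq \chi \leq 1$ that equals one on $[-0.95,0.95]$ and is supported in $[-0.96,0.96]$. These numbers are chosen so that $1/0.95 < 1.06$,
\begin{equation}
\label{e.room}
1.06 + 0.96 K \leq K + 1 - 0.02,
\end{equation}
and
\begin{equation}
\label{e.mobius}
x + y \geq 1.4 \quad \mbox{and} \quad K M_y'(x) \leq 0.97 \quad \mbox{for } x \in J \mbox{ and } |y - y_*| \leq 0.004.
\end{equation}

Let $W^l$ be the space of functions on $J$ with $l$ bounded weak derivatives. Use the norm $\sum_{a \leq l} c_0^a \|\varphi^{(a)}\|_\infty$, where $c_0 = c_0(K)$ is chosen in the next proof. For $k = 0,1$ and $l = 1,2$, define the seminorm $[\varphi]_{k,l} = \|(\varphi/\varphi_*^k)'\|_{W^{l-1}}$. The sum $[\varphi]_{k,l} + |\varphi(0)|$ is comparable to $\|\varphi\|_{W^l}$.

Call a subprobability measure $\pi$ \emph{concentrated} if $1 - \pi(\R) + \int \min\{|y-y_*|,1\} \, d\pi \leq \sqrt\ep$. Given such a measure, define
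\begin{equation*}
(\cL_k \varphi)(x) = K \int \vartheta(x+y) |x+y|^{-k} \varphi(M_y(x)) \, d\pi(y) \quad \mbox{for } x \in J,
\end{equation*}
where the cutoff $\vartheta(x)$ is either $1 - \chi(x)$ or $\chi(1/x)$. The first lemma records the contraction that comes from \eref{mobius}. It holds for both cutoffs, and the notation does not distinguish them.

\begin{lemma}
\label{l.contraction}
If $\pi$ is concentrated, then
\begin{align}
\label{e.contract2}
\|\cL_2 \varphi\|_{W^l} & \leq 0.98 \|\varphi\|_{W^l} && \mbox{for } l = 0,1,2, \\
\label{e.contract1}
[\cL_k \varphi]_{k,l} & \leq 0.98 [\varphi]_{k,l} + o(1) |\varphi(0)| && \mbox{for } k = 0,1 \mbox{ and } l = 1,2, \\
\label{e.invariant}
\|\cL_1 \varphi_* - \varphi_*\|_{W^2} & = o(1).
\end{align}
\end{lemma}

\begin{proof}
The operators given by point masses $\pi = \delta_y$ are bounded on $W^l$ uniformly in $y \in \R$. So it suffices to treat $\pi = \delta_y$ with $y = y_* + o(1)$ and obtain the constant $0.975$. Then $\vartheta(x+y) = 1$ and $\cL_2 \varphi = K M_y' \cdot \varphi \circ M_y$. In the $a$th derivative of this function, the coefficient of $\varphi^{(a)} \circ M_y$ is at most $0.97$ and the other coefficients are bounded. This gives \eref{contract2} when $c_0$ is small. The remaining estimates follow from $(\cL_0 \varphi)' = \cL_2(\varphi')$ and
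\begin{equation*}
\cL_1(\varphi_* \varphi) = \varphi_* \cdot \frac{x+K}{x+K+y-y_*} \cdot \varphi \circ M_y. \qedhere
\end{equation*}
\end{proof}

The norms below treat the attracting and repelling fixed points of $M_{y_*}$ differently. A function of \emph{weight} $k = 2$ is an element of $L^1(\R)$, and a function of weight $k = 1$ is an element of $L^2(\R)$. For $f$ of a specified weight $k$, let
\begin{equation*}
f^\inn = \chi f, \qquad f^\out = (1-\chi) f, \qquad f^\sharp(x) = (U_k f)(-x) = |x|^{-k} f(1/x) \quad \mbox{for } x \in J.
\end{equation*}
Note that $f^\sharp$ determines $f^\out$. For $j = 0,1,2$, define
\begin{equation*}
A_j(f) = \|f^\inn\|_{(W^j)^*}, \qquad B_j(f) = \beta^{3/2} \|f^\inn\|_{H^{1-j}(\R)}, \qquad D_j(f) = \|f^\sharp\|_{W^{2-j}},
\end{equation*}
and $\|f\|_j = A_j(f) + B_j(f) + D_j(f)$, where $H^s$ is the $L^2$ Sobolev space. The norm $\|\cdot\|_j$ will measure $j$th derivatives in the energy.

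The following lemma estimates every term that arises from differentiating \eref{fixed}. It uses no smoothness of $\nu$.

\begin{lemma}
\label{l.multilinear}
Let $\kappa$ be a mixture of the densities $\nu_E$ with $E \in I$. Let $f_1$ have weight $k$, let $f_2, \dots, f_K$ have weight $2$, and let $j = j_0 + \cdots + j_K \leq 2$. Choose $h_r \in \{f_r^\inn, f_r^\out\}$, set $m = \partial^{j_0}(h_1 * \cdots * h_K)$, and give $F = U_k(\kappa * m)$ weight $k$. If every $h_r$ is inner, then
\begin{equation}
\label{e.inner}
\|F\|_j \leq C \prod_r \|f_r\|_{j_r}, \quad D_j(F) \leq C \beta \prod_r \|f_r\|_{j_r}, \quad B_j(F) \leq C \beta^{3/2} \|m\|_{H^{1-j}}.
\end{equation}
Otherwise
\begin{equation}
\label{e.outer}
\|F\|_j \leq C \prod_{h_r \mathrm{\ inner}} A_{j_r}(f_r) \prod_{h_r \mathrm{\ outer}} D_{j_r}(f_r),
\end{equation}
and, when $j = 0$, the bound on $B_0(F)$ holds with $\|f_r^\sharp\|_{W^1}$ in place of $D_0(f_r)$.
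\end{lemma}

\begin{proof}
Step 1. Let $N_k f = x f' + k f$. A change of variables gives
\begin{equation*}
\int_{-1}^1 |U_k f|^2 = \int_{|x| \geq 1} |x|^{2k-2} |f|^2 \quad \mbox{and} \quad \int_{0 < |x| \leq 1} |(U_k f)'|^2 = \int_{|x| \geq 1} |x|^{2k} |N_k f|^2.
\end{equation*}
Apply this to $f_y = f(\cdot - y)$, and use $N_k f_y = (N_k f + y f')_y$, to obtain
\begin{equation}
\label{e.translate}
\begin{aligned}
\|\chi U_k f_y\|_{L^2} & \leq C \jb{y} \|\jb{x}^{k-1} f\|_{L^2}, \\
\|\chi U_k f_y\|_{H^1} & \leq C \jb{y}^3 \big\| \jb{x}^{k-1} |f| + \jb{x}^k (|f'| + |N_k f|) \big\|_{L^2}.
\end{aligned}
\end{equation}
The second bound requires that $|x|^k f(x)$ have the same limit at $\pm\infty$, so that $U_k f_y$ has no jump at zero. Note that $\int \jb{y}^3 \kappa(y) \, dy \leq C$.

Step 2. Suppose every $h_r$ is inner. Then $m$ is supported in $[-0.96K,0.96K]$ and $|\hat h_r(\xi)| \leq C A_{j_r}(f_r) \jb{\xi}^{j_r}$. Use the Sobolev norm of one factor for the first of the following bounds, and the Sobolev norms of two factors with Cauchy--Schwarz for the second:
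\begin{equation*}
\|m\|_{H^{1-j}} \leq C \beta^{-3/2} \prod_r \|f_r\|_{j_r}, \qquad \int \jb{\xi}^{2-j} |\hat m(\xi)| \, d\xi \leq C \beta^{-3} \prod_r \|f_r\|_{j_r}.
\end{equation*}
By \eref{room}, only the part of $\kappa$ on $y \leq K+1-0.02$ contributes to $F^\sharp(x) = (\kappa * m)(-x)$ for $x \in J$. This part has mass at most $C\beta^4$, which gives the bound on $D_j(F)$. The bound on $B_j(F)$ for $j = 0,1$ follows from \eref{translate}. Finally,
\begin{equation}
\label{e.duality}
\int \varphi F^\inn = \iint |x+y|^{k-2} (\chi\varphi)(M_y(x)) \, m(x) \kappa(y) \, dx \, dy.
\end{equation}
Uniformly in $y$, the map from $\varphi$ to $|x+y|^{k-2} (\chi\varphi)(M_y(x))$, regarded as a function of $|x| \leq K$, is bounded in the $W^{j,\infty}$ and $H^1$ norms. This gives the bounds on $A_j(F)$ and $B_2(F)$.

Step 3. Suppose some factor is outer, and normalize the product on the right of \eref{outer} to be one. An outer factor of weight $k_r$ satisfies $|\partial^a h_r| \leq C D_{j_r}(f_r) \jb{x}^{-k_r}$ for $a \leq 2 - j_r$. Place all derivatives on one outer factor, including the $j_r$ derivatives needed to pair with each inner factor. Since $\jb{x}^{-k} * \jb{x}^{-2}$ and $\jb{x}^{-k} * \kappa$ are at most $C \jb{x}^{-k}$, obtain
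\begin{equation*}
|\partial^a (\kappa * m)| \leq C \jb{x}^{-k} \quad \mbox{for } a \leq 2-j.
\end{equation*}
This bounds $D_j(F)$ and $\|F^\inn\|_\infty$, so only $B_0(F)$ remains.

Step 4. For Lipschitz $f$ such that $|x|^k f(x)$ has the same limit at $\pm\infty$, set
\begin{equation*}
|f|_k = \big\| \jb{x}^k \big( |f| + \jb{x} |f'| + \jb{x}^{3/4} |N_k f| \big) \big\|_\infty.
\end{equation*}
Then $|f|_1 \leq C |f|_2$, and $|f^\out|_k \leq C \|f^\sharp\|_{W^1}$ for $f$ of weight $k$. We claim $|f * h|_k \leq C |f|_k |h|_2$. Assume $|f|_k = |h|_2 = 1$. The bounds $|f*h| \leq C \jb{x}^{-k}$ and $|(f*h)'| \leq C$ are immediate. For $x \geq 2$, split the convolution at $x/2$ and integrate by parts to obtain
\begin{align*}
N_k(f*h)(x) = x f(x/2) h(x/2) & + \int_{-\infty}^{x/2} \big( (N_k f)(x-y) + y f'(x-y) \big) h(y) \, dy \\
& + \int_{-\infty}^{x/2} \big( (N_k h)(x-y) + y h'(x-y) \big) f(y) \, dy.
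\end{align*}
The first line is $O(x^{-k-3/4} + x^{-k-1} \log x)$. When $k = 2$, so is the second line. When $k = 1$, its integrand is at most $C (x-y)^{-2} \jb{y}^{-1}$, and the integral is $O(x^{-2} \log x)$. The case $x \leq -2$ is symmetric. This bounds $N_k(f*h)$, and hence $(f*h)'$, as required. The same splitting and dominated convergence show that, at both $\pm\infty$,
\begin{equation*}
|x|^k (f*h)(x) \to \big( \lim |x|^k f \big) \int h + \big( \lim x^2 h \big) \int f,
\end{equation*}
with the last term omitted when $k = 1$. The claim follows.

Thus the convolution of the outer factors is bounded in $|\cdot|_k$, which controls the norms on the right of \eref{translate}. The convolution of $\kappa$ with the inner factors has third absolute moment at most $C \prod A_0(f_r)$. Integrate \eref{translate} against it to bound $B_0(F)$.
\end{proof}

Fix a smooth probability density $\zeta$ supported in $[-1,1]$, and consider the iteration
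\begin{equation}
\label{e.iteration}
\mu_{0,E}(x) = \beta^{-1} \zeta((x - w_E)/\beta), \qquad \mu_{n+1,E} = U_2(\nu_E * \mu_{n,E}^{*K}).
\end{equation}
The energy is often omitted from the notation. If $h, x_1, \dots, x_K$ are independent with densities $\nu, \mu_n, \dots, \mu_n$, then $\mu_{n+1}$ is the density of $x = -1/(E + h + \sum x_r)$. The quadratic equation for $w = w_E$ gives
\begin{equation}
\label{e.centered}
x - w = x w X = \frac{w^2 X}{1 - wX}, \quad \mbox{where } X = h + \sum_{r=1}^K (x_r - w).
\end{equation}
Telescoping $\mu_n^{*K} - (\mu_n^\inn)^{*K}$ gives
\begin{equation}
\label{e.telescope}
\mu_{n+1}^\sharp(x) = (\nu_E * (\mu_n^\inn)^{*K})(-x) + (\cL_2 \mu_n^\sharp)(x),
\end{equation}
where $\cL_2$ is defined using $\pi = K^{-1} \sum_{r=0}^{K-1} \nu_E * (\mu_n^\inn)^{*r} * \mu_n^{*(K-1-r)}$.

The iterates stay close to $w_E$.

\begin{lemma}
\label{l.concentration}
For all $n$ and $E$, $\int |x - w_E|^3 \mu_{n,E}^\inn \leq C \beta^3$ and $\|\mu_{n,E}^\sharp\|_\infty \leq 50\tau$.
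\end{lemma}

\begin{proof}
Let $a_n^3 = \int |x-w|^3 \mu_n^\inn$. Assume $a_n \leq C_1 \beta$ and $\|\mu_n^\sharp\|_\infty \leq 50\tau$, as holds for $n = 0$. Then $\int \mu_n^\out \leq C\tau$, and the measure $\pi$ in \eref{telescope} is concentrated. The first term of \eref{telescope} is at most $\tau$ by \eref{room}, and the second is at most $49\tau$ by \eref{contract2}.

If $|h| \leq 0.005$ and all $|x_r| \leq 0.96$, then $|x| \leq 1/1.07$, and so $K|xw| \leq 0.95$ in \eref{centered}. Minkowski's inequality gives $a_{n+1} \leq 0.95 a_n + C\beta + C(\beta^4 + \tau)^{1/3}$. Since $\tau \leq C\beta^3$, the induction closes when $C_1$ is large.
\end{proof}

Although $\nu$ may oscillate on arbitrarily short scales, the iterates have small Fourier transforms at frequencies beyond $1/\beta$.

\begin{lemma}
\label{l.fourier}
For every $\gamma > 0$, there is an $R = R(K,L,\gamma)$ such that, if $\ep \leq 1/R$, then $|\widehat{\mu_{n,E}^\inn}(\xi)| \leq \gamma$ for all $n$, $E$, and $|\xi| \geq R/\beta$.
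\end{lemma}

\begin{proof}
Let $u_n = (x - w)/\beta$, where $x$ has density $\mu_n$. Since $\int \mu_n^\out = o(1)$, it suffices to prove $\E e^{itu_n} \to 0$ along any sequence of data $(\ep,\beta,\nu,E,n,t)$ with $\ep \to 0$ and $|t| \to \infty$. Pass to subsequences freely. The $u_n$ are tight by \lref{concentration}. The Riemann--Lebesgue lemma handles $n = 0$. For $n \geq 1$, \eref{centered} gives
\begin{equation}
\label{e.phase}
t u_n = t w^2 Y + \beta t \, \frac{w^3 Y^2}{1 - \beta w Y},
\end{equation}
where $Y$ is the sum of $h/\beta$ and $K$ independent copies of $u_{n-1}$.

First suppose $\beta t$ is bounded. Let $\Theta \leq 1$ be the supremum of the total variations of the weak limits of $e^{itx} \P(u_n \in dx)$ over all sequences of this kind. Define $\Theta'$ in the same way with $h/\beta$ in place of $u_n$. The density of $h/\beta$ is at most $C$ and has mass at least $1/2$ in $[-C,C]$. If $\phi$ is continuous and $|\phi| \leq 1$, then the set of $|x| \leq C$ where $\Re(\phi(x) e^{itx}) > 1-s$ has measure at most $C\sqrt s$ for large $|t|$. Choosing $s$ small shows $\Theta' \leq 1 - s/4$. Now $e^{itw^2y} \P(Y \in dy)$ is a convolution of $K+1$ tight sequences of the above form, with $tw^2$ in place of $t$. Its weak limits thus have total variation at most $\Theta' \Theta^K$. As functions of $Y$, both $u_n$ and the last term of \eref{phase} converge locally uniformly along a subsequence. Hence $\Theta \leq \Theta' \Theta^K$, and $\Theta = 0$.

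Next suppose $\beta |t| \to \infty$. Use H\"ormander's estimate \cite{H}: if $\Phi$ is smooth and real and $\partial_a \partial_b \Phi \neq 0$ on a closed square, then the operator with kernel $e^{i\lambda\Phi(a,b)}$ on the square has $L^2$ norm $O(|\lambda|^{-1/2})$, locally uniformly in $\Phi \in C^\infty$. By tightness, restrict every summand of $Y$ to a fixed compact interval. Condition on all summands except $a = h/\beta$ and one copy $b$ of $u_{n-1}$. Both have uniformly bounded densities on the interval, by $\nu \leq C/\beta$ and \eref{centered}. The linear term in \eref{phase} contributes a function of $a$ times a function of $b$. Apply the estimate to the other term with $\lambda = \beta t$.
\end{proof}

The preceding lemmas combine into estimates for the linearized iteration and the transfer operator. For $f$ of weight $k$ and $j = 1,2$, let
\begin{equation*}
\bar A_j(f) = \sup \Big\{ \Big| \int f^\inn \varphi \Big| : \varphi(0) = 0 \mbox{ and } [\varphi]_{2-k,j} \leq 1 \Big\}.
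\end{equation*}
Then $A_j(f)$ is comparable to $\bar A_j(f) + |\int f^\inn \varphi_*^{2-k}|$.

\begin{lemma}
\label{l.linear}
Let $\rho = \nu_E * f_2 * \cdots * f_K$, where each $f_r$ is a probability density with $D_0(f_r) \leq 1$ that satisfies the conclusions of Lemmas \ref{l.concentration} and \ref{l.fourier} at some energy in $I$. If $f$ has weight $k$ and $Tf = K U_k(\rho * f)$, then
\begin{align}
\label{e.linearA}
\bar A_j(Tf) & \leq 0.98 \bar A_j(f) + C \Big| \int f^\inn \varphi_*^{2-k} \Big| + C D_j(f) && \mbox{for } j = 1,2, \\
\label{e.linearB}
B_j(Tf) & \leq \tfrac12 B_j(f) + C A_j(f) + C D_j(f) && \mbox{for } j = 0,1,2.
\end{align}
If also $\|f_r\|_0 \leq C$ and $D_0(f_r) \leq C\beta$, then, with $\cL_k$ defined using $\pi = \rho$,
\begin{equation}
\label{e.linearD}
\|(Tf)^\sharp - \cL_k f^\sharp\|_{W^{2-j}} \leq C \beta \|f\|_j \quad \mbox{for } j = 0,1,2.
\end{equation}
\end{lemma}

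\begin{proof}
The density $\rho$ is concentrated. By \eref{duality} and \eref{outer},
\begin{equation}
\label{e.test}
\int \varphi \, (Tf)^\inn = \int f^\inn \cL_{2-k} \varphi + O(D_j(f) \|\varphi\|_{W^j}),
\end{equation}
so \eref{linearA} follows from \eref{contract1}.

Split $f$ and each $f_r$ into inner and outer parts. The terms with an outer factor contribute at most $C A_j(f) + C D_j(f)$ to $B_j(Tf)$. For the remaining term, split the Fourier integral at $|\xi| = R/\beta$ and use \lref{fourier} to obtain
\begin{equation*}
\|f^\inn * f_2^\inn * \cdots * f_K^\inn\|_{H^{1-j}} \leq \gamma \|f^\inn\|_{H^{1-j}} + C (R/\beta)^{3/2} A_j(f).
\end{equation*}
Insert this in \eref{inner} and fix $\gamma$ small to obtain \eref{linearB}.

Finally, $(Tf)^\sharp(x) - \cL_k f^\sharp(x) = K (\rho * f^\inn)(-x)$. Each term in its expansion is either all inner or contains some $f_r^\out$. In both cases \lref{multilinear} supplies a factor $\beta$.
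\end{proof}

For a family $f_E$ and distinct energies, write $f[E_0] = f_{E_0}$ and
\begin{equation*}
f[E_0,\dots,E_j] = \frac{f[E_1,\dots,E_j] - f[E_0,\dots,E_{j-1}]}{E_j - E_0}.
\end{equation*}
These divided differences are symmetric in the energies and obey the Leibniz rule $(f*h)[E_0,\dots,E_j] = \sum_i f[E_0,\dots,E_i] * h[E_i,\dots,E_j]$. Moreover, $\nu[E_0,\dots,E_j] = (-1)^j \partial^j \kappa / j!$ for a mixture $\kappa$ of the $\nu_E$, by the Hermite--Genocchi formula.

The last lemma is the goal of the section.

\begin{lemma}
\label{l.regular}
After modification on a null set, $E \mapsto \mu_E$ is a continuous map from $I$ to $L^1(\R)$. It satisfies \eref{fixed}, the conclusions of Lemmas \ref{l.concentration} and \ref{l.fourier}, and
\begin{equation}
\label{e.regular}
\|\mu[E_0,\dots,E_j]\|_j \leq C \quad \mbox{and} \quad D_j(\mu[E_0,\dots,E_j]) \leq C\beta \quad \mbox{for } j = 0,1,2.
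\end{equation}
\end{lemma}

\begin{proof}
Step 1. We first prove \eref{regular} for the iterates, uniformly in $n$. It holds for $\mu_0$ by direct computation. Let $j = 0$, so that $A_0(\mu_n) \leq 1$. As long as $D_0(\mu_n) \leq 1$, the estimates \eref{linearB}, \eref{telescope}, \eref{contract2}, and \eref{inner} give
\begin{equation*}
B_0(\mu_{n+1}) \leq \tfrac12 B_0(\mu_n) + C \quad \mbox{and} \quad D_0(\mu_{n+1}) \leq 0.98 D_0(\mu_n) + C \beta \|\mu_n\|_0^K.
\end{equation*}
Induction on $n$ gives $B_0(\mu_n) \leq C$ and $D_0(\mu_n) \leq C\beta$.

Step 2. Let $j \in \{1,2\}$, assume the bounds of lower order, and write $f_n = \mu_n[E_0,\dots,E_j]$. The Leibniz rule gives
\begin{equation*}
f_{n+1} = \frac1K \sum_{r=1}^K T_r f_n + F.
\end{equation*}
Here each $T_r$ is an operator as in \lref{linear} with $k = 2$, and $F$ collects the terms that involve only lower order differences of $\mu_n$. \lref{multilinear} gives $\|F\|_j \leq C$ and $D_j(F) \leq C\beta$. Since $\int f_n = 0$, also $|\int f_n^\inn| \leq C D_j(f_n)$. Thus $a_n = \bar A_j(f_n)$, $b_n = B_j(f_n)$, and $d_n = D_j(f_n)$ satisfy
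\begin{align*}
a_{n+1} & \leq 0.98 a_n + C d_n + C, \\
b_{n+1} & \leq \tfrac12 b_n + C a_n + C d_n + C, \\
d_{n+1} & \leq 0.98 d_n + C \beta (a_n + b_n + d_n + 1).
\end{align*}
For $c_1$ small, $C_1$ large, and then $\ep$ small, the sum $s_n = a_n + c_1 b_n + C_1 d_n$ obeys $s_{n+1} \leq 0.99 s_n + C$. Hence $s_n \leq C$, and the third inequality improves this to $d_n \leq C\beta$.

Step 3. For fixed $\beta$, the bounds with $j = 0$ place the $\mu_{n,E}$ in a compact subset of $L^1(\R)$. The bounds with $j = 1$ make them uniformly Lipschitz in $E$. So a subsequence converges in $C(I;L^1(\R))$, and all the bounds pass to the limit.

To identify the limit, let $g_n(z)$ be the result of $n$ steps of \eref{recursion}, started from independent copies of $w_z + \beta \xi$. Here $\xi$ has density $\zeta$ and $w_z \in \H$ is the continuation of $w_E$. For $E \in I$, the variable $g_n(E+i0)$ has density $\mu_{n,E}$. The recursion is a contraction when $\Im z > \sqrt K$, so $g_n(z) \to g(z)$ there. For $t > 0$, the functions $\E e^{itg_n(z)}$ are holomorphic and bounded by one on $\H$. They therefore converge to $\E e^{itg(z)}$ throughout $\H$, and their boundary values converge weak-$*$ in $L^\infty(dE)$. This says $\int e^{itx} \mu_{n,E}(x) \, dx \to \int e^{itx} \mu_E(x) \, dx$ weak-$*$ on $I$. Hence the limit is $\mu_E$ for almost every $E$, and \eref{fixed} extends to all of $I$ by continuity.
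\end{proof}

\section{The critical energies}

From now on, define $\rho_E$, $T_E$, and $\Lambda(E)$ using the continuous version of $\mu_E$. Then $\Lambda$ is continuous on $I$ by \lref{compact}, and \lref{linear} applies to $T_E$ with $k = 1$. The operators $\cL_1$ are defined using $\pi = \rho_E$. Let
\begin{equation*}
y_E = E + (K-1) w_E = -w_E - 1/w_E.
\end{equation*}
By \lref{concentration}, $\rho_E$ differs by mass $O(\beta^3)$ from $\nu_E * (\mu_E^\inn)^{*(K-1)}$, whose third absolute moment about $y_E$ is $O(\beta^3)$. By the same lemma and \eref{room},
\begin{equation}
\label{e.peak}
\rho_E \leq C\tau \quad \mbox{on } [-2.02,2.02].
\end{equation}

Two observations drive the section. First, $T_E$ is symmetric for an indefinite bilinear form on $L^2(\R)$:
\begin{equation}
\label{e.form}
(f,h) = \int f(1/x) h(x) \frac{dx}{|x|} \quad \mbox{satisfies} \quad (T_E f, h) = K (\rho_E * f * h)(0) = (f, T_E h).
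\end{equation}
Second, if $\lambda \geq 0.99$, $l \in \{1,2\}$, and $\varphi \in W^l$ solves $\lambda \varphi = \cL_1 \varphi + e$, then \eref{contract1} gives
\begin{equation}
\label{e.gap}
\|\varphi - s \varphi_*\|_{W^l} \leq o(1) |s| + C \|e\|_{W^l}, \quad \mbox{where } s = K \varphi(0).
\end{equation}

The first lemma shows the leading eigenfunction has a small outer part.

\begin{lemma}
\label{l.eigenfunction}
For every $E \in I$, $\Lambda(E) \geq 1 - o(1)$. There is a $u \geq 0$ of weight one with $T_E u = \Lambda(E) u$ and
\begin{equation*}
\int u^\inn \varphi_* = 1, \qquad \|u\|_0 \leq C, \qquad D_0(u) \leq C\beta, \qquad \|u^\sharp\|_\infty \leq C \sqrt\tau.
\end{equation*}
\end{lemma}

\begin{proof}
Step 1. By \eref{invariant}, $T_E^*(\chi\varphi_*) \geq (1 - o(1)) \chi\varphi_*$. This gives the lower bound on $\Lambda = \Lambda(E)$, and the Krein--Rutman theorem gives an eigenfunction $u \geq 0$ in $L^2(\R)$. By \eref{regular}, $\mu_E$ and hence $\rho_E$ lie in $H^1(\R)$. Thus $\Lambda u^\sharp(x) = K (\rho_E * u)(-x)$ lies in $W^1$. The bounds on $B_0$ in \lref{multilinear}, with $\mu_E^\inn \in H^1$ controlling the all inner term, now give $u^\inn \in H^1$. So $u \in H^1(\R)$, and then $u^\sharp \in W^2$. Hence $\|u\|_0 < \infty$.

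Step 2. Let $a = \int u^\inn$ and $s = K u^\sharp(0) \geq 0$. By \eref{linearB}, $\|u\|_0 \leq C(a + D_0(u))$. Write $\Lambda u^\sharp = \cL_1 u^\sharp + e$, where $e(x) = K(\rho_E * u^\inn)(-x)$. Then \eref{linearD} and \eref{gap} with $l = 2$ give
\begin{equation}
\label{e.eigenD}
D_0(u) \leq C s + C \beta a \quad \mbox{and} \quad \|e\|_{W^2} \leq C \beta (a+s).
\end{equation}
By \eref{peak}, $\|e\|_\infty \leq C \tau a$. Interpolate to obtain $\|e\|_{W^1} \leq C \sqrt\tau (a+s)$, and use \eref{gap} with $l = 1$ to obtain
\begin{equation}
\label{e.shape}
\|u^\sharp - s\varphi_*\|_\infty \leq o(1) s + C \sqrt\tau (a+s).
\end{equation}

Step 3. Let $u_-$ and $u_+$ be the restrictions of $u$ to $|x| \leq 1$ and $|x| > 1$. Since $(u_\pm,u_\pm) = 0$, the eigenvalue equation gives $(T_E u, u_-) = \Lambda (u_+,u_-) = (T_E u, u_+)$. Cancel the cross terms using \eref{form} to obtain
\begin{equation*}
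(\rho_E * u_- * u_-)(0) = (\rho_E * u_+ * u_+)(0).
\end{equation*}
The left side is at most $C\tau(a+s)^2$ by \eref{peak}. The right side is at least $c (\min_J u^\sharp)^2$, because $x$ and $-y-x$ both lie in $[-C,-1)$ when $-1.4 \leq x \leq -1.1$ and $|y - y_*| \leq 0.004$. With \eref{shape}, this gives $s \leq C\sqrt\tau(a+s)$, and so $s \leq C \sqrt\tau a$. Insert this in \eref{eigenD} and \eref{shape}. Since $u \neq 0$, it follows that $a > 0$, and $u$ can be normalized.
\end{proof}

Testing the eigenvalue equation against the free eigenfunction gives the expansion.

\begin{lemma}
\label{l.expansion}
The estimate \eref{expansion} holds for all $E \in I$.
\end{lemma}

\begin{proof}
Write $w = w_E$, $v = \V V(p)$, and $\alpha_i = \int (x-w)^i \mu_E^\inn$. In \eref{centered}, $\chi(x)(x-w)^i$ is a smooth function of $X$ with bounded derivatives, and $x - w = w^2 X + w^3 X^2 + O(|X|^3)$ near zero. So \eref{fixed} and \lref{concentration} give, up to errors $O(\beta^3)$,
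\begin{equation*}
\alpha_1 = K w^2 \alpha_1 + w^3 b \quad \mbox{and} \quad \alpha_2 = w^4 b, \quad \mbox{where } b = v + K\alpha_2 + K(K-1)\alpha_1^2.
\end{equation*}
The first equation shows $\alpha_1 = O(\beta^2)$. Hence the first two moments of $\nu_E * (\mu_E^\inn)^{*(K-1)}$ about $y_E$ are, up to errors $O(\beta^3)$,
\begin{equation*}
m_1 = \frac{(K-1) w^3 v}{(1-Kw^2)(1-Kw^4)} \quad \mbox{and} \quad m_2 = \frac{(1-w^4) v}{1-Kw^4}.
\end{equation*}

Let $\varphi(x) = 1/(x - 1/w)$. The function $\Psi = U_1(\chi\varphi)$ is smooth with bounded derivatives, and $\Psi(x + y_E) = |w| \varphi(x)$ near $J$. Taylor expansion gives
\begin{equation*}
T_E^*(\chi\varphi) = K \int \Psi(\cdot + y) \rho_E(y) \, dy = K|w| (\varphi - m_1 \varphi^2 + m_2 \varphi^3) + O(\beta^3) \quad \mbox{on } J.
\end{equation*}
Similarly, since $M_{y_E}$ fixes $w$ and has derivative at most $1/2$ on $J$,
\begin{equation*}
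T_E^*(\chi \varphi |x-w|) \leq 0.6 \, \varphi |x-w| + C\beta \quad \mbox{on } J.
\end{equation*}
Integrate both against the eigenfunction $u$ of \lref{eigenfunction}. Its outer part contributes at most $C \|u^\out\|_{L^2} \leq C\sqrt\tau$. The second bound gives $\int |x-w| u^\inn \leq C\beta$, and then the first gives
\begin{equation*}
\Lambda(E) = K|w| \big( 1 - m_1 \varphi(w) + m_2 \varphi(w)^2 \big) + O(\beta^3 + \sqrt\tau).
\end{equation*}
Conclude using $\varphi(w) = -w/(1-w^2)$ and $(K-1)w^2 + (1+w^2)(1-Kw^2) = 1 - Kw^4$.
\end{proof}

The expansion alone allows $\Lambda - 1$ to change sign many times in a short interval. Ruling this out requires the divided differences of $T_E$.

\begin{lemma}
\label{l.drift}
Let $u$ be the eigenfunction of \lref{eigenfunction} at any energy in $I$. For $j = 1,2$ and distinct $E_0, \dots, E_j \in I$, the function $F = T[E_0,\dots,E_j] u$ satisfies $\|F\|_j \leq C$ and $D_j(F) \leq C\beta$. If $j = 1$, then $\int F^\inn \varphi_* \leq -c$.
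\end{lemma}

\begin{proof}
The norm bounds follow from the Leibniz rule and Lemmas \ref{l.multilinear}, \ref{l.regular}, and \ref{l.eigenfunction}. For the last claim, let $\Psi = U_1(\chi\varphi_*)$ and $\Phi(y) = K \int \Psi(x+y) u(x) \, dx$, so that
\begin{equation*}
\int F^\inn \varphi_* = \int \Phi \, \rho[E_0,E_1].
\end{equation*}
The function $\Psi$ and its derivatives lie in $L^2 \cap L^\infty$, and $\Psi(x) = 1/(Kx-1)$ for $x \geq 1.06$. Thus $\Phi$ and its first two derivatives are bounded by $C$. Since $u^\inn \geq 0$ has mass at least $c$ and $\|u^\out\|_{L^2} = o(1)$, also $\Phi'(y_E) \leq -c$. As $dy_E/dE \geq 1$, the first divided differences of $E \mapsto \Phi(y_E)$ are at most $-c$.

The remainder $r_E = \int \Phi \rho_E - \Phi(y_E)$ is $O(\beta)$. Its second divided differences are $O(1)$, by the Leibniz rule and the bounds on $A_j$ and $D_j$ in \eref{regular}. It follows that $r[E_0,E_1] = O(\sqrt\beta)$. Indeed, this is immediate if $|E_1 - E_0| \geq \sqrt\beta$. Otherwise compare with $r[E_0,E']$ for an $E' \in I$ at distance $\sqrt\beta \leq \ep$ from $E_0$.
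\end{proof}

The final lemma counts the critical energies. Given three of them, first differences force the outer part of the eigenfunction to move with the energy, while second differences forbid it.

\begin{lemma}
\label{l.two}
The equation $\Lambda(E) = 1$ has at most two solutions in $I$.
\end{lemma}

\begin{proof}
Suppose $E_0, E_1, E_2$ are distinct solutions, with eigenfunctions $u_0, u_1, u_2$ from \lref{eigenfunction}.

Step 1. The function $f = (u_2 - u_1)/(E_2 - E_1)$ satisfies $\|f\|_1 < \infty$, $\int f^\inn \varphi_* = 0$, and
\begin{equation}
\label{e.first}
f = T_{E_1} f + T[E_1,E_2] u_2.
\end{equation}
By \eref{linearA}, \eref{linearB}, and \lref{drift}, $\|f\|_1 \leq C(1 + D_1(f))$. Let $s = K f^\sharp(0)$. Then \eref{linearD} and \eref{gap} with $l = 1$ give
\begin{equation}
\label{e.fshape}
\|f^\sharp - s\varphi_*\|_{W^1} \leq o(1)(1 + |s|) \quad \mbox{and} \quad \|f\|_1 \leq C(1 + |s|).
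\end{equation}

Step 2. Integrate \eref{first} against $\chi\varphi_*$. Use \eref{test}, \eref{invariant}, and \lref{drift} to obtain
\begin{equation*}
c \leq \Big| \int f^\inn (\cL_1 \varphi_* - \varphi_*) \Big| + C D_1(f) \leq o(1) + C|s|.
\end{equation*}
Hence $|s| \geq c$.

Step 3. Let $F_1 = T[E_0,E_1] u_0$ and $F_2 = T[E_0,E_1,E_2] u_0$. The symmetry \eref{form} gives $(T[E_0,E_i] u_0, u_i) = 0$ for $i = 1,2$. Subtract these identities and divide by $E_2 - E_1$ to obtain
\begin{equation}
\label{e.second}
(F_1, f) + (F_2, u_2) = 0.
\end{equation}
The form vanishes on pairs of inner parts. So, for any $F$ and $h$ of weight one and $j = 1,2$,
\begin{equation*}
(F,h) = \int F^\inn h^\sharp + \int F^\sharp h^\inn + (F^\out, h^\out) = \int F^\inn h^\sharp + O(D_j(F) \|h\|_{2-j}),
\end{equation*}
and the last integral is at most $A_j(F) D_{2-j}(h)$ in absolute value. By Lemmas \ref{l.eigenfunction} and \ref{l.drift}, this gives $(F_2,u_2) = O(\beta)$. By \eref{fshape}, it also gives
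\begin{equation*}
(F_1,f) = s \int F_1^\inn \varphi_* + o(1)(1 + |s|).
\end{equation*}
Since $\int F_1^\inn \varphi_* \leq -c$, the identity \eref{second} forces $s = o(1)$. This contradicts Step 2 when $\ep$ is small.
\end{proof}

\section{The mobility edge}

It remains to assemble the lemmas.

\begin{proof}[Proof of \tref{nosc}]
By Lemmas \ref{l.cocycle} and \ref{l.summable}, almost surely and for every $p$, the measure $m_p^{\mathrm{sing}}$ is carried by the energies at which $H\psi = E\psi$ has a nonzero solution in $\ell^2(\T)$. Such a solution lies in the domain of $H$, because the equation gives $V\psi \in \ell^2(\T)$. There are only countably many eigenvalues, so $m_p^{\mathrm{sing}}$ is pure point.
\end{proof}

\begin{proof}[Proof of \tref{criterion}]
By Lemmas \ref{l.irreducible} and \ref{l.upper}, the set $\{\Lambda > 1\}$ almost surely carries no singular spectrum. By \lref{subsolution} and the zero-one law, $g(E+i0)$ is almost surely real for almost every $E$ with $\Lambda(E) \leq 1$. By \eref{recursion}, so is $G_{E+i0}(p,p)$. Thus $\{\Lambda \leq 1\}$ almost surely carries no absolutely continuous spectrum, and $H$ is pure point there by \tref{nosc}.
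\end{proof}

\begin{proof}[Proof of \tref{radius}]
Fix $\ep$ small enough for Sections 4 and 5. Continuity follows from Lemmas \ref{l.compact} and \ref{l.regular}. The other claims are Lemmas \ref{l.expansion} and \ref{l.two}.
\end{proof}

\begin{proof}[Proof of \tref{edge}]
Centering the potential translates the spectrum by $\E V(p)$, leaves $\tau$ unchanged, and preserves \eref{moment} and \eref{regularity} with $(2\beta,2L)$ in place of $(\beta,L)$. So assume $\E V(p) = 0$. Take $\ep$ from \tref{radius}, and let $\beta$ be small in terms of $(K,L,\ep)$.

At $E = K+1$, the function $K|w_E|$ has value $1$ and derivative $-1/(K-1)$, and the coefficient of $\V V(p)$ in \eref{expansion} is $K(K-1)^{-1}(K^2-1)^{-1}$. The main term of \eref{expansion} therefore has derivative at most $-c$ on $I$, and it equals one at an energy
\begin{equation*}
E_* = K + 1 + \frac{K}{K^2-1} \V V(p) + O(\beta^4).
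\end{equation*}
Within $I$, it follows that $\Lambda > 1$ to the left of $E_* - C(\beta^3 + \sqrt\tau)$ and $\Lambda < 1$ to the right of $E_* + C(\beta^3 + \sqrt\tau)$. The continuous function $\Lambda - 1$ thus has opposite signs at the ends of $I$. Having at most two zeros, it changes sign exactly once, at an energy $E_+$ that satisfies \eref{edge}.

By spectral averaging, a deterministic null set of energies almost surely carries no spectral measure. So \tref{criterion} shows $H$ is almost surely absolutely continuous in $I \cap (-\infty,E_+)$ and pure point in $I \cap [E_+,\infty)$.

Changing signs on one side of the bipartition of $\T$ conjugates $H$ to the negative of the operator with potential $-V$. This produces $E_-$ and the corresponding statement on $-I$. Finally, \tref{ds} with $\ep/2$ in place of $\ep$ covers the energies outside $I \cup (-I)$.
\end{proof}

\end{document}
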